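# Flapping without Stokes constants, and blow-up for all but finitely many supercritical defocusing Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the energy-supercritical defocusing nonlinear Schrödinger equation on $\mathbb R^d$ with odd power $p$ has smooth solutions that blow up in finite time, for every pair $(d,p)$ with at most fifteen exceptions. Seven pairs were known. We also prove that the isentropic Euler equations have infinitely many smooth self-similar implosions for every $d\ge2$ and every $\gamma>1$. Both results use a theorem on unfoldings of saddle-nodes that needs no hypothesis on the Stokes constant $S_\infty$. In dimensions three and four the blow-up is driven by the collapse of a vacuum bubble. The proofs are not computer-assisted.

## 1. Introduction

### Known results

Kristiansen [10] showed that the coefficients of the formal centre manifold of a planar saddle-node satisfy $(-1)^n\phi_n/\Gamma(n+a)\to S_\infty$. The interest of $S_\infty$ lies in the unfolding. If $S_\infty\ne0$, the analytic weak manifold of the node "flaps" as the parameter crosses the resonances. Kristiansen and Szmolyan [11] proved this for small nonlinearities.

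The mechanism was discovered by Merle, Raphaël, Rodnianski and Szeftel. They used it to construct smooth implosions of a gas [14], and from these, blow-up [15] for
$$i\psi_t+\tfrac12\Delta\psi=|\psi|^{p-1}\psi,\qquad y\in\mathbb R^d,\quad p>1+\tfrac4{d-2}.\tag{NLS}$$
The condition $S_\infty\neq0$ has been checked in these applications only by computer. The best previous results known to us are the following.

* **Euler.** Infinitely many smooth profiles exist if $S_\infty\ne0$, $\gamma\ne1+2/d$, and a further restriction holds when $d\ge4$ [14]. For $d=2,3$, numerics reduce the exceptions to an unidentified discrete set of $\gamma$. For $d=3$, computer-assisted proofs give one profile for each $\gamma$ and infinitely many for $\gamma=7/5$ [3] and $\gamma=5/3$ [18].
* **NLS.** Blow-up on $\mathbb R^d$ is known for $(d,p)=(5,9),(6,5),(8,3),(9,3)$ [15], with a non-radial extension in [4]. Buck, Carballeira, Gómez-Serrano and Shi [2] gave a computer-assisted proof of self-similar blow-up for $(3,27),(4,9),(5,7)$. Stable blow-up on $\mathbb T^{12}$ for certain large $p$ is obtained in [16].

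### New results

**Theorem A.** *Let $d\ge3$ and let $p\ge p_d$ be an odd integer, where*
$$p_3=27,\quad p_4=9,\quad p_5=7,\quad p_6=5,\quad p_d=3\ \ (d\ge7).$$
*There are $r>2$, $T>0$ and a radial solution $\psi\in\bigcap_kC([-T,0);H^k(\mathbb R^d))$ of (NLS) with*
$$\|\psi(t)\|_{L^\infty}\simeq|t|^{-\frac{2(r-1)}{r(p-1)}}.$$

The supercritical pairs with odd $p$ that are not covered are $(3,7),\dots,(3,25)$, $(4,5)$, $(4,7)$, $(5,3)$, $(5,5)$ and $(6,3)$. The rate is faster than the self-similar one, so the solutions are new also for the three pairs of [2].

For the Euler equations with pressure $\frac{\gamma-1}\gamma\rho^\gamma$, put
$$\ell=\frac2{\gamma-1},\qquad\lambda=(-rt)^{1/r},\qquad Z=\frac{|y|}\lambda .$$
A self-similar flow has radial velocity $\lambda^{1-r}U(Z)$ and $\rho^{\gamma-1}=\lambda^{2-2r}H(Z)$. With $V=Z+U$, the equations are
$$(r-1)U+VU'+H'=0,\qquad 2(r-1)H+VH'+\tfrac2\ell H\big(U'+\tfrac{d-1}ZU\big)=0.\tag{1.1}$$

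A **smooth profile** is an analytic solution on $[0,\infty)$ with $H>0$ even and $U$ odd. A **cavity profile** is an analytic solution on $[1,\infty)$ with $H(1)=V(1)=0$, $V'(1)>0$, and $H>0$ for $Z>1$. In the second case (1.1) gives $H'(1)=r-1$. In both cases we also require:

* Where $H>0$, the function $\frac2\ell H-V^2$ has exactly one zero $Z_*$. Its derivative there is negative, and $V(Z_*)>0$.
* At infinity, $Z^{r-1}U$ and $Z^{2r-2}H$ are analytic in $Z^{-r}$, and the latter has a positive limit.

Set
$$r^*=\frac{d+\ell}{\ell+\sqrt d},\qquad r_+=1+\frac{d-1}{(1+\sqrt\ell)^2},\qquad r_0=\begin{cases}r^*,&\ell\le d,\\ r_+,&\ell\ge d.\end{cases}$$

**Theorem B.** *For every $d\ge2$ and every $\gamma>1$ there are smooth profiles for a sequence of exponents $r_j\uparrow r_0$.*

Equation (NLS) corresponds to $\ell=4/(p-1)$.

**Proposition C.** *A cavity profile with $r>2$ exists for $d=3$ and odd $p\ge27$, for $d=4$ and odd $p\ge9$, and for $(d,p)=(5,7),(7,3)$.*

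**Theorem D.** *Let $p\ge3$ be odd. If there is a smooth or cavity profile with $r>2$, then the conclusion of Theorem A holds with this $r$.*

These statements imply Theorem A. Indeed $r_0>2$ when $\ell<d-2\sqrt d$, and this covers every pair of Theorem A not listed in Proposition C. We make no claim about stability, and we do not decide whether $S_\infty$ vanishes.

**Sources of ideas.** The phase portrait and the use of flapping come from [14]. Continuation in complex time over wide parameter sectors is familiar from the theory of unfolded Stokes phenomena [17]. Cavity flows go back to Hunter [7] and Lazarus [12]. Rigorous constructions are given in [8] and by Kim [9], who adapts the method of [14]. Our proof of Proposition C is independent of these. Solving backwards from the blow-up time goes back to Merle [13], and was used for the defocusing wave equation by Shao, Wei and Zhang [19].

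Auxiliary notation is local to each section, and $C$ denotes varying constants.

## 2. Flapping without a nondegeneracy condition

Let $n\ge1$. Let $F$ be real analytic near $0\in\mathbb R^3$, with $F(0)=0$ and $F_h(0)=n\alpha>0$. Consider
$$x(x^n-\varepsilon)\,\frac{dh}{dx}=F(x,h,\varepsilon).\tag{2.1}$$
For small $\varepsilon>0$ there is a saddle over $x=0$ and a node over $x_\varepsilon=\varepsilon^{1/n}$. Let $h_s$ be the solution that is analytic at the saddle.

**Theorem 2.1.** *Let $h_{in}(x,\varepsilon)$ be a family of real solutions, analytic near $(0,x_1)\times\{0\}$, with $h_{in}(x,0)\to0$ as $x\downarrow0$. For small $\varepsilon>0$, the solutions $h_s$ and $h_{in}$ reach the node from the left and from the right, and remain small near it. One of the following holds.*

*(a) For all small $\varepsilon>0$, $h_{in}$ extends analytically across $x_\varepsilon$ and continues as $h_s$.*

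*(b) For each choice of sign there is a sequence $\varepsilon_j\downarrow0$ for which $h_{in}$ extends analytically across $x_{\varepsilon_j}$ and $h_{in}-h_s$ has that sign to the left of the node.*

*Proof.* **Complex time.** Define $T$ by $x^n=\varepsilon/(1-e^{-\varepsilon T})$. Then $dh/dT=-F/n$, and
$$|x|^n\le C\max\big(|\varepsilon|,\ \operatorname{dist}(T,2\pi i\varepsilon^{-1}\mathbb Z)^{-1}\big).$$
Choose a small $\rho$ such that $|F_h/n-\alpha|\le\alpha/10$ for $|x|,|h|,|\varepsilon|\le\rho$. Take $R$ large and then $|\varepsilon|$ small. Wherever the distance above is at least $R/2$, we have $|x|\le\rho$ and $|F(x,0,\varepsilon)|\le n\alpha\rho/10$. We also have $|h_{in}|<\rho$ at $T=R$, where we use the branch $x\approx R^{-1/n}$.

Call a path *admissible* if it keeps this distance and its direction has argument at most $3\pi/8$ in absolute value. Since $\cos(3\pi/8)>1/5$, the disc $|h|\le\rho$ is forward invariant along admissible paths.

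**A bounded holomorphic function.** Let $\vartheta=\arg\varepsilon\in(-3\pi/4,3\pi/4)$. The exponent $-F_h/\varepsilon$ at $x=0$ is not a positive integer. So $h_s$ exists near $x=0$ and is holomorphic in $\varepsilon$ (Briot–Bouquet).

Follow the ray $T=-R-\sigma e^{-i\vartheta/2}$ from $\sigma=\infty$, where $x=0$, to $\sigma=0$. Then follow the segments $-R\to iR\to R$. This path is admissible, because the ray makes an angle of at least $\pi/8$ with the line $i\varepsilon^{-1}\mathbb R$. It depends continuously on $\varepsilon$. Continuing $h_s$ along it, we find that
$$\Psi(\varepsilon)=(h_{in}-h_s)|_{T=R}$$
is holomorphic and bounded on a sector of opening $3\pi/2$.

**A criterion for analyticity.** Let $\varepsilon>0$. In the strip $0\le\operatorname{Im}T\le\pi/\varepsilon$, the half-line $T>0$ corresponds to $x>x_\varepsilon$ and the upper edge to $0<x<x_\varepsilon$. The admissible paths
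$$\operatorname{Im}T=\max(b,R-|\operatorname{Re}T|),\qquad0\le b\le\pi/\varepsilon,$$
continue $h_s$ to the strip minus a triangle, and $h_s$ is real on the upper edge. Segments issuing from $R$ continue $h_{in}$ to the part of the strip where $\operatorname{Im}T\le\operatorname{Re}T-R$.

The difference of the two solutions satisfies a linear equation. At $T_*=R+(1+i)\pi/\varepsilon$ it therefore equals
$$\Delta(\varepsilon)=\Psi(\varepsilon)\exp\big(-(1+i)\pi\tilde\alpha(\varepsilon)/\varepsilon\big),\qquad|\tilde\alpha-\alpha|\le\alpha/10,$$
with $\tilde\alpha$ continuous.

If $\Delta(\varepsilon)$ is real, then $h_{in}$ is bounded on the half-strip $\operatorname{Re}T>\operatorname{Re}T_*$ and real on both edges. This half-strip is a half-disc in the local coordinate $e^{-\varepsilon T}=1-\varepsilon/x^n$ at the node. By Schwarz reflection and removal of singularities, $h_{in}$ is analytic at $x_\varepsilon$. To the left of $x_\varepsilon$, the difference $h_{in}-h_s$ has the sign of $\Delta$. In particular, $\Psi\equiv0$ gives (a).

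**Winding.** Let $\Psi\not\equiv0$ and put $k=1/\varepsilon$. One of the two functions $\Psi(\varepsilon)\pm\overline{\Psi(\bar\varepsilon)}$ is not identically zero. For large $k_0$, it is a bounded holomorphic function of $(k-k_0)^{2/3}$ in the right half-plane. By the Blaschke condition it has $O(K^{2/3})$ zeros with $k_0+1\le k\le K$. Between consecutive zeros, $\Psi$ stays in a half-plane.

Suppose that $\Delta$ avoids one of the two open real half-axes for all large real $k$. Then the argument of the exponential factor changes by at most $3\pi$ between consecutive zeros. Its total change up to $K$ is thus $O(K^{2/3})$. But this change is comparable to $K$. The contradiction proves (b). ∎

## 3. The profiles

### 3.1 The phase plane

Put $\eta=r-1$, $\delta=d-1$, $m=d-\ell\eta$, $V=ZX$, $H=\frac\ell2Z^2u$, and
$$z=m-dX,\qquad D=u-X^2,\qquad K=\delta X(X-1)+\eta\big(1+(\ell-1)X\big).$$
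Then (1.1) becomes $D\,Z\partial_Z(X,u)=(\dot X,\dot u)$, where
$$\dot X=zD-XK=z(u-u_1),\qquad\dot u=2u(u_2-u),\tag{3.1}$$
$$u_1=X^2+\frac{XK}z=\frac{X(1-X)(X+\eta)}z,\qquad u_2=X^2+\frac K\ell .$$
Thus $Z$ increases along (3.1) in $D>0$ and decreases in $D<0$. With $X_5=m/(d+\ell)$,
$$g:=u_1-u_2=\frac{(d+\ell)(X-X_5)K}{\ell z},\qquad\dot D=2\big(1+\tfrac1\ell\big)X^2K\ \text{ on }D=0.\tag{3.2}$$

Let $1<r\le r_+$. The roots $X_3\le X_2$ of $K$ are given by
$$X=\frac1{1+\tau},\qquad\eta=\frac{\delta\tau}{(1+\tau)(\ell+\tau)},$$
with $\tau\le\sqrt\ell$ for $X_2$ and $\tau\ge\sqrt\ell$ for $X_3$. At the *sonic points* $P_i=(X_i,X_i^2)$, $i=2,3$,
$$z=X\frac{\tau(d\tau+\ell)}{\ell+\tau}>0,\qquad K'=\delta X\frac{\ell-\tau^2}{\ell+\tau},\qquad(d+\ell)(X-X_5)=X\frac{\ell^2-d\tau^2}{\ell+\tau}.$$
The value $\tau=\ell/\sqrt d$ corresponds to $r^*$. The Jacobian $J$ of (3.1) at $P_i$ has negative trace and determinant $2zug'$. The ratio $k$ of its eigenvalues satisfies
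$$\frac{(k+1)^2}k=\frac{\ell\,[(d+1)(\tau^2+\ell)+2(\ell+1)\tau]^2}{2\delta(\ell-\tau^2)(\ell^2-d\tau^2)}.\tag{3.3}$$
At a node we take $k\ge1$.

At $P_2$ the off-diagonal entries $z$ and $2uu_2'$ of $J$ are positive. So the eigenvalues are real and distinct, and $P_2$ has an analytic strong stable manifold $\Sigma$ of negative slope. For $r<r_0$, $P_2$ is a stable node.

**The centre.** In the variables $(X,1/u)$, with time $\log Z$, the point $(m/d,0)$ is a saddle with eigenvalues $-d$ and $2$. Its unstable orbit $\Gamma_0$ gives a solution with $U/Z$ and $H$ analytic in $Z^2$, and $H(0)>0$.

Along $\Gamma_0$ we have $u/u_1\to d/(d+2)$ as $Z\to0$. So for $r\le r_0$ it starts in the region
$$\{X_2<X<m/d,\ u_2<u<u_1\}\subset\{D>0\}.$$
This region is forward invariant because $u_2'>0$, and $X$ and $u$ decrease in it. Hence $\Gamma_0$ tends to $P_2$, and it is not contained in $\Sigma$.

**The vacuum boundary.** The origin is a saddle of (3.1). Its unstable orbit $\Gamma_1$ in $u>0$ has slope $\eta(\ell+2)/(\ell m)$. Along it, $d\log Z/dX=D/\dot X$ is analytic at $X=0$ with value $(\ell+2)/(2m)$. This gives the required behaviour at $Z=1$.

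Let $\ell<d$. Then $g<0<K$ on $(0,X_3)$. By (3.1) and (3.2), $\Gamma_1$ is a bounded graph over $(0,X_3)$ lying in $\{u>u_1,\ D>0\}$. It either tends to $P_3$ as $X\uparrow X_3$ or crosses the line $X=X_3$ above $P_3$.

**Crossing a sonic point.** Suppose an analytic invariant curve passes through $P_i$ along an eigenvector with nonzero eigenvalue. It is a graph over $X$, since $z\ne0$. By (3.2), the parabola $D=0$ is tangent to an eigenvector only if $K'=0$, and that eigenvalue is then zero. So $D$ and $\dot X$ have simple zeros on the curve. The corresponding solution of (1.1) is therefore analytic in $Z$ and crosses $D=0$ transversally.

**Infinity.** The region $\mathcal W=\{X>X_2,\ 0<u<X_2^2\}$ lies in $\{D<0,\ u<u_2\}$. As $Z$ increases, orbits stay in $\mathcal W$, $u$ decreases, and $X$ stays bounded because $\dot X\sim X^3$. So they tend to $(1,0)$. In the variables $(1-X,\sqrt u)$, with time $\log Z$, the linearization there is $-r\,\mathrm{Id}$. Poincaré's linearization theorem gives the required behaviour at infinity.

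### 3.2 Applying Theorem 2.1

Call an orbit that tends to a sink *regular* if it lies on a smooth analytic curve through the sink. We use four collisions of zeros of $g$, each occurring at $r=\bar r$.

| orbit | case | $\bar r$ | $x$ | $\varepsilon$ | $n$ | node |
|---|---|---|---|---|---|---|
| $\Gamma_0$ | $\ell<d$ | $r^*$ | $X-X_5$ | $X_2-X_5$ | 1 | $P_2$ |
| $\Gamma_0$ | $\ell=d$ | $r^*$ | $X-X_5$ | $(X_2-X_5)^2$ | 2 | $P_2$ |
| $\Gamma_0$ | $\ell>d$ | $r_+$ | $X-X_3$ | $X_2-X_3$ | 1 | $P_2$ |
| $\Gamma_1$ | $\ell<d$ | $r_+$ | $X_2-X$ | $X_2-X_3$ | 1 | $P_3$ |

In the second row, $X_5=(X_2+X_3)/2$ and $\varepsilon=(1-\eta)^2/4-\eta/\delta$ is a local coordinate for $\eta$. In the other rows, $\varepsilon$ is a local coordinate for $\tau$.

**Lemma 3.1.** *Suppose that at $r=\bar r$ the orbit in the table tends to $P_2$ and is not contained in $\Sigma$. Then one of the following holds.*

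*(a) For all $r<\bar r$ near $\bar r$, it is regular and tangent to the weak direction of the node.*

*(b) It extends to a profile for a sequence $r_j\uparrow\bar r$.*

*Proof.* Put $u=u_1-gh$. Then $du/dX=2u(1-h)/(zh)$, that is,
$$g\,\frac{dh}{dX}=u_1'-g'h-\frac{2(u_1-gh)(1-h)}{zh}.$$
At the collision, $g=g'=0$ and $u_1'=u_2'>0$. There the right side has a zero $h_0\in(0,1)$ with positive $h$-derivative. In each row, $g\,\partial_X$ is a positive analytic multiple of $x(x^n-\varepsilon)\partial_x$. So $h-h_0$ solves an equation of the form (2.1).

At $r=\bar r$ the orbit is a centre manifold. Hence $du/dX\to u_1'$ and $h\to h_0$. Theorem 2.1 applies, and its first alternative gives (a).

In the second alternative, choose the sign so that the continued orbit lies below the graph $u_s=u_1-gh_s$ joining the saddle to the node. Between these points $K<0$, and $u_s$ lies between $u_1$ and $u_2$. So the region $0<u<u_s$ lies in $D<0$. As $Z$ increases, the orbit can leave it only through $X=X_2$, into $\mathcal W$.

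The closure of this region contains just two equilibria. As $Z$ increases, the node repels, and the saddle attracts only $u_s$, which comes from the node. By Poincaré–Bendixson, the orbit does leave the region. This gives (b). ∎

To exclude (a) we use the Poincaré–Dulac theorem with parameters [1]. Consider an analytic family of planar sinks, near a parameter value at which the eigenvalues are real. There are local coordinates $\xi$, analytic also in the parameter, of the following kind.

* If $k\notin\{2,3,\dots\}$ at that value, then $\dot\xi=J\xi$. The orbit through $\xi$ is regular if and only if $\xi\wedge J\xi=0$.
* If $k=N\ge2$ at that value, then $\dot\xi_1=\lambda_1\xi_1$ and $\dot\xi_2=\lambda_2\xi_2+c\,\xi_1^N$. The orbit through $\xi$ is regular if and only if
$$\xi_1\big[(\lambda_2-N\lambda_1)\xi_2+c\,\xi_1^N\big]=0.\tag{3.4}$$

Thus, for an analytic family of orbits, the regular parameters are locally the zeros of an analytic function.

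### 3.3 Proof of Theorem B

Put $X=1-\eta W$. The system and the orbit $\Gamma_0$ extend analytically to $\eta=0$, where
$$\dot W=W-(dW-\ell)u,\qquad\dot u=2u(1-u).$$
The node is $(\ell/\delta,1)$, with eigenvalue $-\delta$ along $u=1$ and second eigenvalue $-2$. The orbit $\Gamma_0$ is
$$W=\sum_{j\geq0} W_ju^{-j},\qquad W_0=\frac\ell d,\qquad W_j=\frac{2j-1}{2j+d}\,W_{j-1}.$$
Suppose that alternative (a) of Lemma 3.1 holds. By analytic continuation, $\Gamma_0$ is then regular for every $\eta\in[0,r_0-1)$. We show that this is false.

If $d\ge4$, the line $u=1$ is the strong manifold. Regularity at $\eta=0$ would make $W$ analytic at $u=1$. This contradicts Pringsheim's theorem, since the series has positive coefficients and radius of convergence one.

If $d=3$, the Jacobian at $\eta=0$ is a nontrivial Jordan block. Only the orbits on $u=1$ are regular.

If $d=2$, then $W=\ell/(1+\sqrt{1-1/u})$. This curve is tangent to the weak direction, and $u_{WW}=2/\ell^2$ at the node. By (3.4) with $N=2$, the curves $\Gamma_0$ for small $\eta$ have the form $\xi_2=c(\eta)\xi_1^2$, with $c(\eta)$ analytic. Hence $u_{XX}\sim2/(\ell\eta)^2$ at $P_2$.

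On the other hand, the slope $u_X=2uu_2'/(2u+\lambda_1)$ at $P_2$ stays bounded, since $\lambda_1\to-1$. Differentiating $\dot u=u_X\dot X$ twice at $P_2$ therefore gives $(2\lambda_1-\lambda_2)u_{XX}=O(1)$. By (3.3), $k-2\simeq\eta$. So $u_{XX}=O(1/\eta)$, a contradiction. ∎

### 3.4 Proof of Proposition C

In all the listed cases, $\ell\le2<d$ and $r_+>2$.

In the region $X_3\le X\le X_2$, $u>X_2^2$, we have $\dot X>0>\dot u$, and $du/dX=O(u)$ for large $u$. So the left branch of $\Sigma$ is a graph in $D>0$ that extends slightly beyond $X_3$. It can therefore be compared with $\Gamma_1$. The conditions that $\Gamma_1$ lies strictly below or strictly above $\Sigma$ are open in $r\in[2,r_+]$.

**Step 1: $\Gamma_1$ lies below $\Sigma$ at $r=2$.** Put $a=X_2$ and $b=\delta a^2-1>0$. Then
$$K=(a-X)(a^{-1}-\delta X),\qquad am=b+2,\qquad a\ell=(1-a)(\delta a-1).$$
On the parabola $D=\kappa X(a-X)$, the derivative of $D-\kappa X(a-X)$ along (3.1) equals $X(a-X)Q(X)$. Here $Q$ is quadratic, with leading coefficient $2\delta(\kappa-1)(1+\ell^{-1}-\kappa)$, and
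$$Q(0)=\kappa(b+2)(\kappa_0-\kappa),\qquad\kappa_0=\frac{\ell+2}{\ell(b+2)}<1+\frac1\ell,$$
$$Q(a)=(1-a^2)\kappa^2+(b-2)\kappa-2b(1+\ell^{-1}).$$
For $\kappa=1$ we have $Q(a)<0$. For $\kappa=\kappa_0$, the inequality $Q(a)<0$ reads
$$\frac{a(1+a)(\ell+2)}{(\delta a-1)(b+2)}<2+b+b^2+\frac{\ell b(b+2)}{\ell+2}.\tag{3.5}$$
We check (3.5) in each case.

* For $(4,9)$, $(5,7)$, $(7,3)$ we have $a=\frac23,\frac34,\frac12$. The left side is $\frac{25}{21},\frac7{13},\frac35$ respectively.
* For $(3,27)$ we have $a=(37+\sqrt{17})/52$. The left side is $2.329\ldots$ and the right side is $2.354\ldots$.
* For $d=3,4$, increasing $p$ increases $a$ and $b$. This decreases the left side, because $a(1+a)/(\delta a-1)$ is decreasing for $a<1$. For $d=3$ and $p\ge29$ we have $b>0.32$, so the right side exceeds $2.4$.

Take $\kappa$ slightly larger than $\max(1,\kappa_0)$. Then $Q$ is convex and negative at $0$ and $a$, hence negative on $[0,a]$. So orbits cross this arc of the parabola only downwards. Since $\kappa>\kappa_0$, $\Gamma_1$ starts below it. The inequality $Q(a)<0$ says that the slope of the parabola at $P_2$ lies between the slopes of the two eigenvectors. Hence the left branch of $\Sigma$ lies above it.

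**Step 2: shooting.** If $\Gamma_1\subset\Sigma$ for some $r\in(2,r_+]$, then the right branch of $\Sigma$ enters $\mathcal W$ and we have a profile. Otherwise $\Gamma_1$ lies below $\Sigma$ at $r_+$. It then tends to $P_2=P_3$, and Lemma 3.1 applies. It remains to exclude alternative (a).

**Step 3: excluding (a).** For every $\tau>\sqrt\ell$, the point $P_3$ is a sink. On this range the right side of (3.3) has negative derivative, as one sees by dividing numerator and denominator by $\tau^4$. Its limit at infinity is $\ell(d+1)^2/(2d\delta)<4$. So $P_3$ is a focus for large $\tau$.

Assume (a). Let $(\sqrt\ell,\tau_1)$ be the maximal interval on which $\Gamma_1$ tends to $P_3$ within $X<X_3$, is regular, and is tangent to the weak direction. Then $\tau_1<\infty$. At $\tau_1$ the orbit still tends to $P_3$, since crossing above $P_3$ is an open condition. By §3.2 it is regular for all $\tau$ near $\tau_1$.

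If $k(\tau_1)=1$ this is impossible, since $P_3$ is a focus for $\tau>\tau_1$. So $k(\tau_1)>1$. Take a point $\xi(\tau)$ of $\Gamma_1$ depending analytically on $\tau$, with $\xi_1$ the weak coordinate. In the nonresonant case $\xi_2\equiv0$. In the resonant case the bracket in (3.4) vanishes identically, and $\lambda_2-N\lambda_1$ has a simple zero.

In both cases $\xi_1(\tau_1)\ne0$. So $\Gamma_1$ lies on an analytic family of curves tangent to the weak direction, and all three properties persist beyond $\tau_1$. This contradicts maximality. ∎

## 4. An approximate solution to all orders

Fix a profile with $r>2$, and put $\nu=1/(p-1)=\ell/4\le\frac12$. The function $e^{b+i\phi}$ solves (NLS) when the following two expressions vanish:
$$\mathcal B=\phi_t+\tfrac12|\nabla\phi|^2+e^{b/\nu}-\tfrac12(\Delta b+|\nabla b|^2),\qquad\mathcal C=b_t+\nabla\phi\cdot\nabla b+\tfrac12\Delta\phi .$$

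Choose a smooth radial function $\Lambda>0$ on $\{t\le0\}\setminus\{(0,0)\}$ with $\Lambda(\sigma^rt,\sigma y)=\sigma\Lambda(t,y)$, and with $\Lambda=\lambda$ for $Z\le Z_*+1$. We use the coordinates $s=-\log\Lambda$ and $Z\in[0,\infty]$. Smoothness at $Z=0$ refers to the variable $Z^2$. Smoothness at $Z=\infty$, which is $t=0$, refers to $Z^{-r}$. Put
$$\phi=\Lambda^{2-r}\Phi,\qquad b=B+2\nu(r-1)s,\qquad\epsilon=e^{-\omega s},\qquad\omega=\tfrac23(r-2)>0.$$

For $Z\le Z_*+1$, the errors $f_1=\Lambda^{2r-2}\mathcal B$ and $f_2=\Lambda^r\mathcal C$ are
$$\begin{aligned}f_1&=\Phi_s+(r-2)\Phi+Z\Phi_Z+\tfrac12\Phi_Z^2+e^{B/\nu}-\tfrac12\epsilon^3(\Delta B+B_Z^2),\\ f_2&=B_s+2\nu(r-1)+(Z+\Phi_Z)B_Z+\tfrac12\Delta\Phi.\end{aligned}\tag{4.1}$$
For larger $Z$ the corresponding expressions have coefficients that are smooth up to $Z=\infty$. Again $s$ appears explicitly only through the factor $\epsilon^3$.

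Without the $\epsilon^3$ term, the profile gives a stationary solution that is smooth up to $Z=\infty$. For $Z\le Z_*+1$ it is
$$\Phi_0=-\frac{ZU+\frac12U^2+H}{r-2},\qquad B_0=\nu\log H,$$
and $\Phi_0'=U$. With $\mathcal D=\partial_s+V\partial_Z$, the linearization there is
$$\mathcal L_0(\varphi,\beta)=\Big((\mathcal D+r-2)\varphi+\tfrac H\nu\beta,\ \ \mathcal D\beta+B_0'\varphi_Z+\tfrac12\Delta\varphi\Big).$$

In the cavity case put $x=Z-1$. An *expansion* means an asymptotic series in real powers and nonnegative integer powers of the logarithm, with finitely many terms up to any order, which may be differentiated termwise. The symbol $O^*$ ignores powers of logarithms.

### 4.1 The outer problem

**Lemma 4.1.** *Let $g=(g_1,g_2)(Z)$ be smooth where $H>0$ and at $Z=\infty$. In the cavity case, assume that $g$ has an expansion as $x\downarrow0$ with $g_1,\,xg_2=O^*(x^{-\theta})$, where $0\le\theta<\nu$. For real $\mu_0$ and an integer $j\ge0$, the equation*
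$$\mathcal L_0(\varphi,\beta)=e^{-\mu_0s}s^jg$$
*has a solution equal to $e^{-\mu_0s}$ times a polynomial in $s$. The coefficients of this polynomial are smooth in the same sense. In the cavity case they have expansions with $\varphi_Z,\,x\beta=O^*(x^{-\theta})$.*

*Proof.* Eliminate $\beta$ by the first equation. This gives the acoustic wave equation for $\varphi$. First take its right side to be $e^{-\mu s}f(Z)$, with $\mu\in\mathbb C$. We obtain a second-order ODE depending polynomially on $\mu$. For $Z\le Z_*+1$ it is
$$\Big(\frac12-\frac{\nu V^2}H\Big)\varphi''+\Big(\frac{d-1}{2Z}+\frac{\nu H'}H+\frac{2\mu\nu V}H+c_1\Big)\varphi'-\frac\nu H(\mu-r+2)\Big(\mu+\frac{VH'}H\Big)\varphi=f,\tag{4.2}$$
where $c_1=(2-r)\nu V/H-V(\nu V/H)'$ is smooth.

*Left endpoint.* In the cavity case (4.2) has the form
$$x\varphi''+(2\nu+O(x))\varphi'+O(1)\varphi=O^*(x^{-\theta}).$$
Integrating $(x^{2\nu}\varphi')'$ from $x=0$ gives a Volterra equation. The integrals converge since $\theta<2\nu\le1$. For each prescribed value of $\varphi$ at the endpoint, iteration gives a solution, entire in $\mu$, with the stated expansion. In the smooth case the same argument applies in the variable $Z^2$, with $d/2$ in place of $2\nu$, and gives a smooth solution.

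*Sonic point.* With $\xi=Z-Z_*$, the equation is
$$\xi\varphi''+(c(\mu)+O(\xi))\varphi'+O(1)\varphi=\text{smooth},$$
where $c$ is affine and nonconstant. Given $\varphi(Z_*)$, the Taylor coefficients are determined recursively, with denominators $c(\mu)+i$, $i=0,1,\dots$. The remainder after a Taylor polynomial of degree greater than $|c(\mu)|+1$ solves a Volterra equation as before. This gives a unique smooth solution, meromorphic in $\mu$. It extends smoothly to $Z=\infty$, because the level sets of $Z$ with $Z>Z_*$, including $t=0$, are noncharacteristic.

*Matching.* The two free endpoint values can be chosen, meromorphically in $\mu$, so that the two solutions agree. The only obstruction is that the Wronskian of the two homogeneous solutions might vanish identically.

In that case, for some real $\mu\ll0$ there would be a homogeneous solution, smooth from the left endpoint up to $Z_*$, with a positive maximum on this interval. The zero-order coefficient in (4.2) is negative, so the maximum is neither interior nor at $Z=0$. At $Z=1$ in the cavity case, the equation forces $\varphi'/\varphi>0$. At $Z_*$ it forces $\varphi'/\varphi<0$. So the maximum is not at these endpoints either.

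We have found a meromorphic family of solutions $\varphi_\mu$. The right side $e^{-\mu_0s}s^jf$ is then produced by the real part of
$$(-1)^jj!\operatorname*{Res}_{\mu=\mu_0}\frac{e^{-\mu s}\varphi_\mu}{(\mu-\mu_0)^{j+1}}.\qquad∎$$

For a smooth profile, Lemma 4.1 successively removes the errors of order $\epsilon^3,\epsilon^6,\dots$, each of which is polynomial in $s$. A cavity profile also needs a boundary layer.

### 4.2 The vacuum layer

Hastings and McLeod [6] proved that for every $\alpha>0$ the equation $Y''=\xi Y+2Y|Y|^\alpha$ has a positive solution with the following behaviour. It is asymptotic to a multiple of the Airy function at $+\infty$, and to $(-\xi/2)^{1/\alpha}$ at $-\infty$. After scaling, we obtain $A>0$ with
$$\tfrac12A''=A^p-(r-1)\zeta A,\qquad A\sim((r-1)\zeta)^\nu\quad(\zeta\to+\infty).$$
At $-\infty$ the nonlinear term is negligible to all orders, so $A$ and its derivatives have Airy asymptotics.

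Call a smooth function on $\mathbb R$ *tame* if it has an expansion at $+\infty$ and all its derivatives grow at most polynomially at $-\infty$.

**Lemma 4.2.** *The function $A$ has an expansion $((r-1)\zeta)^\nu(1+c_1\zeta^{-3}+\cdots)$ at $+\infty$. If $F$ is tame and $O^*(\zeta^{-\theta})$ at $+\infty$, then*
$$\mathcal M\beta:=\tfrac1\nu A^{p-1}\beta-\tfrac12A^{-2}(A^2\beta')'=F$$
*has a tame solution that is $O^*(\zeta^{-1-\theta})$ at $+\infty$.*

*Proof.* We have $\mathcal M1>0$, and $\mathcal M\zeta^{2N}\gtrsim|\zeta|^{2N-1/2}$ for large $|\zeta|$. So $C_1\zeta^{2N}+C_2$ is a barrier for suitable constants. Solving the Dirichlet problem on $[-R,R]$ and letting $R\to\infty$ gives a polynomially bounded solution $\beta$. The equation bounds its derivatives polynomially.

Both the equation for $A$ and the equation for $\beta$ have formal solutions of the stated form at $+\infty$, because the undifferentiated terms dominate. The difference between the true solution and a long truncation is polynomially bounded. It solves a linear equation with potential $\simeq\zeta$ and forcing $O(\zeta^{-N})$. By the maximum principle it is $O(\zeta^{-N})$. Interpolation gives the expansions of the derivatives. ∎

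**Function classes.** Put $\zeta=x/\epsilon$, and work in the region $\zeta\ge-s$ with $s$ large. Let $\varrho=(x^2+\epsilon^2)^{1/2}$ near $x=0$ and $\varrho\simeq1$ elsewhere. Fix two cutoffs:

* $\chi_i(x)$ equals $1$ near $x=0$ and is supported in $Z<Z_*$;
* $\chi_o(\zeta)$ equals $0$ for $\zeta\le1$ and $1$ for $\zeta\ge2$.

An *inner term* is a function $\chi_i\epsilon^\alpha s^jF(\zeta)$ with $F$ tame. An *outer term* is a function $\chi_o\epsilon^\alpha s^jg(Z)$, where $g$ is smooth on $(1,\infty]$ and has an expansion at $x=0$.

Let $\mathcal P$ consist of the functions that, for every $N$, are finite sums of such terms plus a remainder $O(\epsilon^N)$. Estimates are always understood to hold also after repeated application of $\partial_s$ and $\varrho\partial_Z$, or of smooth vector fields near $Z=\infty$. This is the usual algebra of polyhomogeneous functions [5].

Re-expanding the terms gives each $f\in\mathcal P$ an inner series, at fixed $\zeta$, and an outer series, at fixed $x>0$. The two lead to the same double series in the overlap $\epsilon\ll x\ll1$. Write $f\in\mathcal P^{\alpha,\sigma}$ if they start at orders at least $\epsilon^\alpha$ and $\epsilon^\sigma$ respectively. Equivalently,
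$$f=O^*\big(\varrho^\alpha(\epsilon/\varrho)^\sigma\big).$$
Orders add under multiplication, and $\partial_Z$ lowers $\alpha$ by one. Because the double series agree, each term of either series of $f\in\mathcal P^{\alpha,\sigma}$, with its cutoff, belongs to $\mathcal P^{\alpha,\sigma}$. Subtracting leading terms of one series therefore improves one index and preserves the other.

For corrections and errors we use
$$\mathcal X^{\alpha,\sigma}=\{(\varphi,\beta):\varphi,\varphi_Z\in\mathcal P^{\alpha,\sigma},\ \beta\in\mathcal P^{\alpha-1,\sigma}\},\qquad\mathcal Y^{\alpha,\sigma}=\mathcal P^{\alpha,\sigma}\times\mathcal P^{\alpha-1,\sigma}.$$

**First approximation.** Continue the profile analytically across $Z=1$, and set
$$B^{(1)}=B_0+\chi_i\log\frac{A(\zeta)}{((r-1)\zeta)^\nu}.$$
Near $x=0$ this means $\log A(\zeta)+\nu\log\frac{\epsilon H}{(r-1)x}$, which is smooth. Insert $(\Phi_0,B^{(1)})$ in (4.1). The equation for $A$ gives $f_1\in\mathcal P^{2,3}$. Also $f_2\in\mathcal P^{0,3}$, and near $x=0$,
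$$f_2=(\omega+V/x)(\zeta A'/A-\nu).$$

The leading inner term of $f_2$ is cancelled by taking $\Phi^{(1)}=\Phi_0+\chi_i\epsilon^2\Phi_1(\zeta)$, where $\Phi_1(0)=0$ and
$$\Phi_1'=(\omega+V'(1))\Big((1+2\nu)A^{-2}\int_{-\infty}^\zeta A^2-\zeta\Big).$$
We have $\Phi_1'=O(\zeta^{-2\nu})$ at $+\infty$. By the Airy asymptotics,
$$\partial_\zeta^j\Phi_1=O(|\zeta|^{2-j})\qquad(\zeta\to-\infty).\tag{4.3}$$
The error of $(\Phi^{(1)},B^{(1)})$ lies in $\mathcal Y^{2,1+2\nu}\subset\mathcal Y^{1+\nu,1+\nu}$.

Let $\mathcal L$ be the linearization of the full equations at $(\Phi^{(1)},B^{(1)})$. Its coefficients satisfy
$$Z+\Phi^{(1)}_Z,\ e^{B^{(1)}/\nu}\in\mathcal P^{1,0},\qquad B^{(1)}_Z\in\mathcal P^{-1,0}$$
near $x=0$. Hence $\mathcal L$ maps $\mathcal X^{\alpha,\sigma}$ to $\mathcal Y^{\alpha,\sigma}$. For $\zeta\ge2$, the difference $\mathcal L-\mathcal L_0$ gains a factor $\epsilon/\varrho$.

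**Iteration.** Suppose that an approximation differs from the first one by an element of $\mathcal X^{1+\nu,1+\nu}$ and has error in $\mathcal Y^{n,n}$, where $n\ge1+\nu$. Adding $W\in\mathcal X^{n,n}$ changes the error by $\mathcal LW$ modulo $\mathcal Y^{n+\nu,n+\nu}$. Indeed, every other term contains an extra factor $\beta$, $\varrho\beta_Z$ or $\varphi_Z/\varrho$ coming from $\mathcal X^{1+\nu,1+\nu}$, and such factors lie in $\mathcal P^{\nu,\nu}$. We make three corrections.

1. Modulo $\mathcal Y^{n,n+\nu}$, the error is a finite sum of outer terms $\chi_o\epsilon^{n+\theta}s^jg$, with $0\le\theta<\nu$ and $g$ as in Lemma 4.1. Let $(\varphi,\beta)$ be the solution given by that lemma, and subtract
$$\big(\varphi|_{x=0}+\chi_o(\varphi-\varphi|_{x=0}),\ \chi_o\beta\big)\in\mathcal X^{n,n}.$$
The error is now in $\mathcal Y^{n,n+\nu}$.

2. Modulo $\mathcal P^{n+\nu,n+\nu}$, $f_1$ is a finite sum of inner terms $\chi_i\epsilon^{n+\nu-\theta}s^jF$, with $0<\theta\le\nu$ and $F=O^*(\zeta^{-\theta})$. Subtract
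$$\chi_i\epsilon^{n+\nu-\theta-1}s^j\mathcal M^{-1}F\in\mathcal P^{n-1,n+\nu}$$
from $B$. The first component of $\mathcal L$ acts on it as $\epsilon\mathcal M$, up to terms that gain a factor $\varrho$. So now $f_1\in\mathcal P^{n+\nu,n+\nu}$, and still $f_2\in\mathcal P^{n-1,n+\nu}$.

3. Modulo $\mathcal P^{n+\nu-1,n+\nu}$, $f_2$ is a finite sum of inner terms $\chi_i\epsilon^{n+\nu-\theta-1}s^jF$, with $0<\theta\le\nu$ and $F=O^*(\zeta^{-1-\theta})$. Since $\theta<2\nu$, the tame function $\tilde F=2A^{-2}\int_{-\infty}^\zeta A^2F$ is $O^*(\zeta^{-\theta})$. Subtract
$$\chi_i\epsilon^{n+\nu-\theta+1}s^j\int_0^\zeta\tilde F\in\mathcal P^{n+1,n+\nu}$$
from $\Phi$. This cancels those terms of $f_2$, and changes $f_1$ only by an element of $\mathcal P^{n+1,n+\nu}$.

The error is now in $\mathcal Y^{n+\nu,n+\nu}$, so the iteration continues indefinitely.

### 4.3 Summation and cutoffs

For either type of profile, sum the corrections with cutoffs $\chi(\epsilon/\epsilon_n)$, where $\epsilon_n\downarrow0$ rapidly (Borel's lemma). We obtain $(\Phi,B)$ whose errors, with all derivatives, are $O(\epsilon^N)$ for every $N$. Put $a=e^b$.

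In the cavity case we extend $a$ and $\phi$ to the whole ball $\Omega=\{|y|<\lambda\}$. In the smooth case we set $\Omega=\emptyset$.

Extend $V$ smoothly to $[0,1]$ so that $V\le0$, $V=0$ near $0$, and $V$ agrees with its analytic continuation near $1$. Extend $\Phi_0$ by $\Phi_0'=V-Z$. On $[0,1]$ we then have
$$q_0:=(r-2)\Phi_0+Z\Phi_0'+\tfrac12\Phi_0'^2=\tfrac{r-1}2(1-Z^2)+\tfrac12V^2+(r-2)\int_1^ZV\ \simeq\ |x|.\tag{4.4}$$

Let $\varphi^0(s)=(\Phi-\Phi_0)|_{Z=1}=O^*(\epsilon^{1+\nu})$. For $-s\le\zeta\le0$,
$$\Phi-\Phi_0-\varphi^0=\epsilon^2\Phi_1+O^*(\epsilon^{2+\nu}).$$
Multiply this difference, and also $a$, by a cutoff in $\zeta/s$ that equals $1$ for $\zeta\ge-s/2$ and $0$ for $\zeta\le-s$. Every new error in (NLS) contains a factor $A(\zeta)$ with $\zeta\le-s/2$. That factor is $O(e^{-cs^{3/2}})$, which is $O(\epsilon^N)$ for every $N$.

Finally, in both cases, interpolate to $a=1$ and $\phi=0$ outside a small fixed ball in $y$. Define
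$$q=\phi_t+\tfrac12|\nabla\phi|^2+a^{p-1},\quad L=-\tfrac12\Delta+q,\quad D_t=\partial_t+\nabla\phi\cdot\nabla,\quad\mathcal T=D_t+\tfrac12\Delta\phi .$$
Let $\mathcal F$ be the space of smooth radial functions on $[-T,0]\times\mathbb R^d$ that are constant for large $|y|$ and vanish to infinite order at $(0,0)$.

**Proposition 4.3.** *For small $T$, the functions $a$ and $\phi$ are smooth on $([-T,0]\times\mathbb R^d)\setminus\{(0,0)\}$ and have the following properties.*

1. *Near $(0,0)$ each of their derivatives is $O(\Lambda^{-C})$, and $a\ge\Lambda^C$ outside $\Omega$. Moreover $\|a(t)\|_\infty\simeq\lambda^{-2\nu(r-1)}$.*
2. *$La\in\mathcal F$ and $\mathcal Ta\in\mathcal F$.*
3. *$|\nabla^2\phi|\le C/|t|$.*
4. *In $\Omega$ we have $q>0$ and $|D_tq|+|\Delta^2\phi|\le Cq/|t|$.*

*Proof.* Items 1 and 2 follow from the construction, since $La=a\mathcal B$ and $\mathcal Ta=a\mathcal C$ before the cutoffs are applied. For item 3, the derivatives of $\Phi$ up to order two are bounded, by (4.3) and the definition of $\mathcal X^{1+\nu,1+\nu}$. Also $\Lambda^{-r}\le C/|t|$.

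For item 4, (4.4) gives in $\Omega$
$$\lambda^{2r-2}q=q_0+\epsilon A^{p-1}+O^*(\epsilon^{1+\nu})\simeq\varrho.$$
Here $D_t=\lambda^{-r}(\partial_s+O(\varrho)\partial_Z)$, so $|D_tq|\le Cq/|t|$. By (4.3), $|\Delta^2\phi|\le C\lambda^{-r-2}\epsilon^{-2}$. Finally, $q\ge c\lambda^{2-2r}\epsilon=c\lambda^{-2}\epsilon^{-2}$. ∎

## 5. Proof of Theorem D

### Flattening the error in time

For $\psi=e^{i\phi}w$, equation (NLS) reads
$$i\mathcal Tw=Lw+(|w|^{p-1}-a^{p-1})w.\tag{5.1}$$
The nonlinearity is polynomial because $p$ is odd. Multiplication by any derivative of $a$ or $\phi$ preserves $\mathcal F$.

Write $w_0=a+\tilde a$. Choose $\tilde a(0,\cdot)$ smooth and radial, equal to $0$ near $y=0$ and to $-1$ for large $|y|$. Equation (5.1) determines all time derivatives of $\tilde a$ at $t=0$. By Proposition 4.3 they are flat at $y=0$, and they vanish outside a fixed ball.

By Borel's lemma, some $\tilde a\in\mathcal F$ has this Taylor series. Then $w_0$ has compact support, and its residual in (5.1) is $O(|t|^N)$ in $H^k$ for all $N$ and $k$.

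### The linear estimate

Put $G=(p-1)a^{p-1}$. The linearization of (5.1) at $w_0$ is
$$i\mathcal Tv=\mathcal Hv+Mv,\qquad\mathcal Hv=Lv+G\operatorname{Re}v,\qquad Mv=M_1v+M_2\bar v,\tag{5.2}$$
with $M_1,M_2\in\mathcal F$.

**Lemma 5.1.** *For small $T$ and each odd $k$, radial solutions of (5.2) satisfy*
$$\|v(t)\|_{H^k}\le|\tau|^{-C_k}\|v(\tau)\|_{H^k},\qquad-T\le t\le\tau<0 .$$

*Proof.* Let $f=v/a$ outside $\Omega$, and extend $f$ to $\Omega$ by its constant boundary value. Then $v=af+v^\perp$ with $v^\perp\in H^1_0(\Omega)$. Define
$$\mathcal N=\int a^2|\nabla f|^2+\int_\Omega\big(|\nabla v^\perp|^2+q|v^\perp|^2\big)+\int G(\operatorname{Re}v)^2+\int|v|^2 .$$
Proposition 4.3(1) and the trace inequality on $\lambda<|y|<2\lambda$ give
$$\big|f|_\Omega\big|^2\le|t|^{-C}\mathcal N,\qquad\int\min(1,\Lambda)^C|\nabla v|^2\lesssim\mathcal N\le|t|^{-C}\|v\|_{H^1}^2.\tag{5.3}$$

Let $\langle\cdot,\cdot\rangle$ be the real $L^2$ inner product. Consider a real symmetric operator $P=-\operatorname{div}(\mathsf A\nabla)+\mathsf m$ with $Pa\in\mathcal F$. Integration by parts gives
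$$\langle Pv,v\rangle=\int a^2\,\mathsf A\nabla f\cdot\nabla\bar f+\int_\Omega\big(\mathsf A\nabla v^\perp\cdot\nabla\overline{v^\perp}+\mathsf m|v^\perp|^2\big)+\mathcal R,\tag{5.4}$$
$$\mathcal R=\int a(Pa)|f|^2+2\operatorname{Re}\int_\Omega(Pa)f\,\overline{v^\perp}.$$
Outside $\Omega$ the quotient $Pa/a$ is bounded. Inside $\Omega$, $Pa=O(|t|^N)$ for every $N$. So (5.3) gives
$$|\mathcal R|\le C\|v\|_2^2+C|t|\,\mathcal N.$$

Taking $P=L$ in (5.4) shows that, for large $C_1$ and small $T$,
$$\mathcal E:=\langle\mathcal Hv,v\rangle+C_1\|v\|_2^2\simeq\mathcal N.$$

The spatial part of $\mathcal T$ is skew-symmetric. Hence (5.2) gives
$$\frac d{dt}\langle\mathcal Hv,v\rangle=\langle[\mathcal T,L]v,v\rangle+\int(D_tG)(\operatorname{Re}v)^2-2\langle\mathcal Hv,iMv\rangle .$$
We bound the three terms in turn.

* The commutator is
$$[\mathcal T,L]=\operatorname{div}(\nabla^2\phi\,\nabla)+D_tq+\tfrac14\Delta^2\phi,$$
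and $[\mathcal T,L]a=\mathcal T(La)-L(\mathcal Ta)\in\mathcal F$. By (5.4) and Proposition 4.3(3,4), the first term is $O(\mathcal N/|t|)$.
* We have $D_tG+\frac{p-1}2G\Delta\phi\in\mathcal F$. So the second term is $O(\mathcal N/|t|)$.
* Integrate by parts once in the third term. The flatness of $M_1,M_2$ and (5.3) show that it is $O(\mathcal N)$.

Similarly, $\big|\frac d{dt}\|v\|_2^2\big|\le C\|G\|_\infty^{1/2}\mathcal N$, and $\|G\|_\infty^{1/2}\simeq\lambda^{1-r}\le C/|t|$. Therefore $|\mathcal E'|\le C\mathcal E/|t|$. Together with (5.3), this proves the case $k=1$.

The function $\tilde v=e^{i\phi}v$ solves an equation
$$i\tilde v_t+\tfrac12\Delta\tilde v=V_1\tilde v+V_2\bar{\tilde v},$$
in which each derivative of $V_1$ and $V_2$ is $O(|t|^{-C})$. Its time derivative solves the same equation with a source of size $|t|^{-C}\|\tilde v\|_{H^k}$. So the $H^k$ estimate and Duhamel's formula bound $\tilde v_t$ in $H^k$. The equation then bounds $\tilde v$ in $H^{k+2}$. Induction on $k$ completes the proof. ∎

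### The exact solution

Let $S(t,\tau)$ be the propagator of (5.2). For $w=w_0+v$, equation (5.1) is (5.2) with the additional terms $R+\mathcal Q(v)$ on the right. Here $R$ is the residual of $w_0$, and $\mathcal Q$ is a polynomial in $v,\bar v$ without constant or linear part. The coefficients of $\mathcal Q$ and their derivatives are $O(|t|^{-C})$.

Fix an odd $k>d/2$ and consider
$$v(t)=\int_t^0S(t,\tau)\big[iR(\tau)+i\mathcal Q(v(\tau))\big]\,d\tau$$
on the ball of radial functions with $\|v(t)\|_{H^k}\le|t|^N$. By Lemma 5.1, the right side is $O(|t|^{2N-C})$ and has Lipschitz constant $O(T^{N-C})$, where $C$ is independent of $N$. For large $N$ and small $T$ the map is a contraction.

By uniqueness, the fixed points obtained for larger $k$ and $N$ agree with this one near $t=0$. Persistence of regularity for bounded solutions then shows that $\psi=e^{i\phi}(w_0+v)$ lies in $C([-T,0);H^k)$ for every $k$. Finally, $|\psi|=a+O(1)$, so
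$$\|\psi(t)\|_\infty\simeq\lambda^{-2\nu(r-1)}\simeq|t|^{-\frac{2(r-1)}{r(p-1)}}.$$
This proves Theorem D, and with it Theorem A. ∎
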